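\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\sfu{{\sf u}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dist{\operatorname{dist}}
\renewcommand\Re{\operatorname{Re}}

\begin{document}

\title[Isaacs equations with finitely many controls]
{Singular solutions and generic uniqueness for Isaacs equations with finitely many controls}
\author{Claude}
\date{Autonomous unpublished manuscript}

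\keywords{Fully nonlinear equations, Isaacs equations, viscosity solutions, singular solutions}
\subjclass[2020]{35J60, 35K55, 35B65, 35D40}

\begin{abstract}
We prove that in dimensions $d\geq5$ a uniformly elliptic Isaacs equation with constant coefficients and finitely many controls can have viscosity solutions that are not classical. The H\"older exponent of the gradient can be arbitrarily small, and for any given $p>5$ the Hessian can fail to be in $L_p$. Such solutions persist under all small perturbations of the matrices, so that these equations fill an open set. Therefore, even for finite games, uniqueness for continuous coefficients cannot be derived from solvability in Sobolev spaces. We show that uniqueness is nevertheless generic: in certain one-parameter families of parabolic Isaacs equations with merely continuous leading coefficients and measurable lower order terms it can fail only for countably many values of the parameter.
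\end{abstract}

\maketitle

\section{Introduction}

Let $\bS$ be the space of symmetric $d\times d$ matrices with scalar product $\langle M,Q\rangle=\tr MQ$ and the corresponding norm $|M|$. For $\delta\in(0,1]$ let $\bS_\delta$ consist of the matrices whose eigenvalues are in $[\delta,\delta^{-1}]$, and set
$$
\cM^+_\delta(M)=\max_{a\in\bS_\delta}\langle a,M\rangle,\qquad
\cM^-_\delta(M)=\min_{a\in\bS_\delta}\langle a,M\rangle .
$$
By $\cF_\delta$ we denote the set of functions $F$ on $\bS$ which are positively homogeneous of degree one and satisfy
$$
\cM^-_\delta(M-Q)\leq F(M)-F(Q)\leq\cM^+_\delta(M-Q),\qquad M,Q\in\bS .
$$
We are interested in the parabolic Isaacs equations
\begin{equation}\label{par}
\partial_tu+\sup_{\alpha\in A}\inf_{\beta\in B}
\big[\langle a^{\alpha\beta}(t,x),D^2u\rangle+b^{\alpha\beta}(u,Du,t,x)\big]=0
\end{equation}
and, above all, in their simplest stationary version
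\begin{equation}\label{fin}
\max_{\alpha\in A}\min_{\beta\in B}\langle a^{\alpha\beta},D^2u\rangle=0,
\end{equation}
where the sets of controls $A,B$ are \emph{finite} and $a^{\alpha\beta}\in\bS_\delta$ are \emph{constant}. The left-hand side of \eqref{fin} is $F(D^2u)$ for some $F\in\cF_\delta$.

\begin{definition}
An upper semicontinuous function $u$ is a viscosity subsolution of $F(D^2u)=f(x,u)$, where $f$ is continuous, if $F(D^2\phi(x_0))\geq f(x_0,u(x_0))$ whenever $\phi\in C^2$ and $u-\phi$ has a local maximum at $x_0$. Supersolutions are defined symmetrically. A solution is a continuous function which is both.
\end{definition}

There are two classical ways to prove uniqueness for \eqref{par}. One of them compares the equation at two nearby points. It needs the $a^{\alpha\beta}$ to be H\"older continuous in $x$ with exponent above, or slightly below, $1/2$ (see \cite{IL,Tr,JS} and, for \eqref{par} with measurable lower order terms, Krylov \cite{Kr17}). The other one is to find a solution in $W^{1,2}_{d+1,\rm loc}$, which then coincides with every viscosity solution having the same boundary values \cite{CKS}. This needs only continuity of the coefficients, provided that solutions of the equations with frozen coefficients are regular enough, as they are in the convex case.

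The known equations with singular solutions correspond to games with infinitely many controls. One could therefore hope that the second way stays open for finite games, or at least for generic ones. Our main result is that it does not.

In Section \ref{sec main} we state the results on singular solutions and reduce them to a stability theorem. Section \ref{sec NV} contains two facts about the singular solution of Nadirashvili and Vl\u adu\c t. In Section \ref{sec op} we use them to build an operator for which this solution is nondegenerate. The stability theorem is proved in Section \ref{sec proof}. Section \ref{sec uniq} is independent of the others. There we show that the H\"older condition in \cite{Kr17} can be dropped for all but countably many values of a parameter.

\section{Singular solutions for finitely many controls}\label{sec main}

Here is the main result of the article.

\begin{theorem}\label{thm finite}
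Let $d\geq5$ and $\chi\in(0,1)$. Then there exist a finite set $A=B$ and a nonempty open set of arrays $(a^{\alpha\beta})$ of positive definite matrices with the following property. For each of these arrays, equation \eqref{fin} has a viscosity solution $u\not\equiv0$ in $\bR^d$ which depends only on $x^1,\dots,x^5$ and is positively homogeneous of some degree $\nu\in(1,1+\chi)$. In no neighborhood of the origin does $u$ belong to $C^{1+\chi}$, or to $W^2_p$ with $p\geq5/(1-\chi)$.

For the same arrays these assertions also hold with $\min_\beta\max_\alpha$ in place of $\max_\alpha\min_\beta$.
\end{theorem}

We derive it from the following theorem, in which the perturbed operator is only required to be close to $F_0$ in the uniform norm.

\begin{theorem}\label{thm stable}
Let $d\geq5$ and $\mu\in(1,2)$. Then there exist $\delta_0\in(0,1)$ and $F_0\in\cF_{\delta_0}$ such that for any $\delta\in(0,\delta_0]$ and $\varepsilon>0$ there is an $\eta>0$ with the following property. If $F\in\cF_\delta$ and
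\begin{equation}\label{close}
|F(M)-F_0(M)|\leq\eta|M|,\qquad M\in\bS,
\end{equation}
then the equation $F(D^2u)=0$ has a viscosity solution $u\not\equiv0$ in $\bR^d$ which depends only on $x^1,\dots,x^5$ and is positively homogeneous of a degree $\nu\in(1,2)$ with $|\nu-\mu|<\varepsilon$.
\end{theorem}

\begin{remark}
Solutions of \eqref{fin} are of class $C^{2+\kappa}$ for some $\kappa>0$ if $d=2$, by Nirenberg's theorem, and if $A$ or $B$ is a singleton, by the Evans--Krylov theorem (see \cite{CC95,Kr18}). Cabr\'e and Caffarelli \cite{CC03} proved the same for the nonconvex equation $\min\{L_1u,\max(L_2u,L_3u)\}=0$ with three linear operators. To the best of our knowledge, it has been unknown whether this regularity holds for all finite $A$ and $B$.

Nonclassical solutions of uniformly elliptic equations were discovered by Nadirashvili and Vl\u adu\c t \cite{NV07}. Examples in dimension five are given in \cite{NTV,NV13}, and recently Chu \cite{Ch} obtained large singular sets for $d\geq5$. In \cite{NV13}, which is the work closest to ours, the operator is built to fit one explicit function and is invariant under rotations. It cannot be of the form \eqref{fin}. Indeed, if the operator in \eqref{fin} is rotation invariant, then its finitely many gradients are multiples of $I$, and the equation is $\Delta u=0$.

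Merely approximating the operator of \cite{NV13} by finite ones shows that $C^{1+\chi}$-estimates cannot be uniform in the number of controls. It does not produce a singular solution of any of the approximating equations. This is what Theorem \ref{thm stable} provides.
\end{remark}

\begin{remark}
The function $u$ from Theorem \ref{thm finite} is also a solution of the corresponding parabolic equation \eqref{par} with $b^{\alpha\beta}=0$, and viscosity solutions of that equation are unique. Take $\chi\leq1/6$. We see that for any $d\geq5$ there is an open set of finite games with constant coefficients for which the Cauchy--Dirichlet problem with some continuous data has no solution in $W^{1,2}_{d+1,\rm loc}$.
\end{remark}

\begin{remark}
Our proof gives no bound on the number of controls. It says nothing about $d=3,4$ or about the case in which each player has two controls. We also do not decide whether uniqueness holds for \emph{every} finite game with continuous coefficients. Theorem \ref{thm generic} below is only a generic result.
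\end{remark}

{\bf Proof of Theorem \ref{thm finite}}. Take $F_0$ and $\eta$ from Theorem \ref{thm stable} with $\mu=1+\chi/2$, $\varepsilon=\chi/2$, and $\delta=\delta_0/2$. We use a finite version of the min-max representation of Lipschitz functions (cf.\ \cite{Ev}). Choose finitely many matrices $M_\alpha$, $\alpha\in A$, of unit norm such that any matrix of unit norm is within distance $\eta\delta_0/(4\sqrt d)$ of one of them. For $\alpha,\beta\in A$ and $\lambda\in[0,1]$ we have
$$
\lambda F_0(M_\alpha)-(1-\lambda)F_0(M_\beta)\leq
\max_{a\in\bS_{\delta_0}}\langle a,\lambda M_\alpha-(1-\lambda)M_\beta\rangle .
$$
By the minimax theorem there is an $a^{\alpha\beta}\in\bS_{\delta_0}$ which serves for all $\lambda$ at once, that is,
$$
\langle a^{\alpha\beta},M_\alpha\rangle\geq F_0(M_\alpha),\qquad
\langle a^{\alpha\beta},M_\beta\rangle\leq F_0(M_\beta).
$$
Hence for any $\gamma\in A$
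$$
F_0(M_\gamma)\leq\max_\alpha\min_\beta\langle a^{\alpha\beta},M_\gamma\rangle
\leq\min_\beta\max_\alpha\langle a^{\alpha\beta},M_\gamma\rangle\leq F_0(M_\gamma).
$$
Elements of $\cF_{\delta_0}$ are Lipschitz continuous with constant $\sqrt d/\delta_0$. Therefore both the max-min and the min-max operator satisfy \eqref{close} with $\eta/2$ in place of $\eta$. If each $a^{\alpha\beta}$ is changed by a matrix of norm less than $\min(\eta,\delta_0)/2$, both operators stay in $\cF_\delta$ and satisfy \eqref{close}. Theorem \ref{thm stable} now yields $u$.

Since $u$ is homogeneous of degree $\nu\in(1,1+\chi)$ and $u\not\equiv0$, it is not in $C^{1+\chi}$ near the origin. Suppose that $u\in W^2_p$ near the origin with $p\geq5/(1-\chi)$. Let $I(r)$ be the integral of $|D^2u|^p$ over the ball of radius $r$ in $\bR^5$. Then $I(r)=r^{5-p(2-\nu)}I(1)\geq I(1)$ for $r\leq1$, whereas $I(r)\to0$ as $r\downarrow0$. Thus $u$ is affine, which is impossible. \qed

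\section{The Hessian of the Nadirashvili--Vl\u adu\c t function}\label{sec NV}

Until the last paragraph of Section \ref{sec proof} we assume that $d=5$, and $\mu\in(1,2)$ is fixed. Let $S$ be the unit sphere in $\bR^5$. We write $x=(y,z,w)\in\bR\times\mathbb C\times\mathbb C$ and identify $x$ isometrically with the traceless symmetric $3\times3$ matrix
$$
\frac{y}{\sqrt6}\begin{pmatrix}-1&0&0\\0&-1&0\\0&0&2\end{pmatrix}
+\frac1{\sqrt2}\begin{pmatrix}w_1&w_2&z_1\\w_2&-w_1&z_2\\z_1&z_2&0\end{pmatrix}.
$$
The Cartan cubic is
$$
P(x)=\sqrt6\,\tr x^3=y^3+\tfrac32y|z|^2-3y|w|^2+\tfrac{3\sqrt3}2\Re(\bar wz^2).
$$
Set
$$
s=3-\mu\in(1,2),\qquad U(x)=P(x)|x|^{-s}.
$$
We use the main result of \cite{NV13}, which is as follows.

\begin{theorem}[Nadirashvili--Vl\u adu\c t]\label{thm NV}
There is a uniformly elliptic function $G$ on $\bS$ such that $G(D^2U(x))=0$ for $0<|x|<1$.
\end{theorem}

By this theorem and the homogeneity of $U$, there is a $\delta_*\in(0,1)$ such that
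\begin{equation}\label{hyp}
\cM^-_{\delta_*}(Q)\leq0\leq\cM^+_{\delta_*}(Q)
\end{equation}
for all $Q=D^2U(x)-D^2U(x')$ with $x,x'\neq0$. Nothing else about $G$ is used below.

\begin{lemma}\label{lem emb}
The mapping $x\mapsto D^2U(x)$ is a smooth embedding of $\bR^5\setminus\{0\}$ into $\bS\setminus\{0\}$.
\end{lemma}

Proof. We show how to recover $x$ from $D^2U(x)$. Write $x=r\theta$ with $\theta\in S$, and set $p=P(\theta)$, $n=DP(\theta)$. Then $D^2U(x)=r^{1-s}M$, where
\begin{equation}\label{M}
M=D^2P(\theta)-s(\theta\otimes n+n\otimes\theta)-spI+s(s+2)p\,\theta\otimes\theta .
\end{equation}
In matrix notation $DP(x)=3\sqrt6\,(x^2-|x|^2I_3/3)$. Since $\tr x^4=|x|^4/2$, we get $|DP|^2=9|x|^4$. Also $\Delta P=0$, so that $2|D^2P|^2=\Delta|DP|^2=252|x|^2$. By these identities and Euler's formula
$$
\theta\cdot n=3p,\quad|n|^2=9,\quad D^2P(\theta)\theta=2n,\quad
D^2P(\theta)n=18\theta,\quad|D^2P(\theta)|^2=126 .
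$$
It follows that
$$
\tr M=s(s-9)p,\qquad|M|^2=18(s^2-4s+7)+cp^2,
$$
where $c$ depends only on $s$. Hence, with $c'=c/(s(s-9))^2$,
$$
|D^2U(x)|^2-c'(\tr D^2U(x))^2=18(s^2-4s+7)r^{2-2s}>0 .
$$
As $s\neq1$, this determines $r$, and then $M$ and $p$.

Next, define $V\in\bR^5$ by $V_i=\langle D^2D_iP,M\rangle$, which is a linear function of $M$. Its values at $D^2P(\theta)$, $\theta\otimes n+n\otimes\theta$, $I$, and $\theta\otimes\theta$ are $126\theta$, $36\theta$, $0$, and $2n$, respectively. Thus
$$
V=(126-36s)\theta+2s(s+2)p\,n .
$$
In particular, $V\cdot\theta>0$. Being a nonzero traceless $3\times3$ matrix, $V$ has a simple eigenvalue. Since $V$ commutes with $\theta$, the corresponding eigenvector is also an eigenvector of $\theta$.

Conjugations by orthogonal $3\times3$ matrices are isometries of $\bR^5$ preserving $U$. By applying one of them, chosen in terms of $V$ alone, we may assume that this eigenvector is the third basis vector. Then $\theta=(y,0,w)$, and the $z$-component of $n$ is zero as well. By \eqref{M}, the quadratic form of $M$ restricted to the $z$-plane is
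$$
\zeta\mapsto(3y-sp)|\zeta|^2+3\sqrt3\,\Re(\bar w\zeta^2).
$$
It determines $y$ and $w$.

Simple eigenvalues and their eigenvectors depend smoothly on the matrix. Therefore all the above steps make sense and are smooth in a neighborhood in $\bS$ of any given value of $D^2U$. Our mapping thus has smooth local left inverses, and the lemma is proved. \qed

Denote by $\Sigma$ the image of this embedding. Since $\mu\neq2$, it is a cone with a smooth compact cross-section. Its tangent space at $D^2U(x)$ is
$$
T_x=\{D^2D_eU(x):e\in\bR^5\},
$$
where $D_e$ is the derivative along $e$. This space is five-dimensional, depends only on $x/|x|$, and contains $D^2U(x)$. By passing to the limit we see that \eqref{hyp} holds for $Q\in T_x$. Hence every nonzero element of $T_x$ has eigenvalues of both signs.

The next lemma says that, locally, the only deformations of $U$ which keep the Hessian on $\Sigma$ to first order are the obvious ones.

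\begin{lemma}\label{lem rigid}
Let $\Phi$ be smooth in a nonempty open subset of $\bR^5\setminus\{0\}$, and let $D^2\Phi(x)\in T_x$ there. Then there are $c\in\bR$ and $e\in\bR^5$ such that in some ball
\begin{equation}\label{rigid}
D^2\Phi=cD^2U+D^2D_eU .
\end{equation}
\end{lemma}

Proof. Let $\cZ(x)$ be the space of $5\times5$ matrices $Z$ such that
$$
D^3U(x)(Z\xi,\xi',\xi'')=D^3U(x)(\xi,Z\xi',\xi'')\qquad\text{for all }\xi,\xi',\xi'' .
$$
This is the center of the cubic form $D^3U(x)$ in the sense of Harrison \cite{Ha}. Since $D^3U$ is symmetric, $Z$ can be moved to any of the three places. In particular, $Z\in\cZ(x)$ implies $Z^2\in\cZ(x)$.

First we show that $\cZ(e_0)=\bR I$ for $e_0=(1,0,0)$. For $y>0$
$$
U=y^\mu+\tfrac12y^{\mu-2}\big((3-s)|z|^2-(6+s)|w|^2\big)
+\tfrac{3\sqrt3}2y^{\mu-3}\Re(\bar wz^2)+O(|z|^4+|w|^4).
$$
Hence the cubic term in the Taylor expansion of $U$ at $e_0$ is
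$$
C(y,z,w)=k_0y^3+y(k_1|z|^2+k_2|w|^2)+\tfrac{3\sqrt3}2\Re(\bar wz^2),\qquad k_0k_1k_2\neq0 .
$$
Set $Q[e]=D^2C(e)$. The matrix $Q[e_0]$ is diagonal and invertible. Put $R[e]=Q[e_0]^{-1}Q[e]$. For $Z\in\cZ(e_0)$ we have $Q[Ze]=Q[e]Z=Z^*Q[e]$. It follows that $Z=R[Ze_0]$ and that $Z$ commutes with every $R[e]$.

Let $Y=\{Ze_0:Z\in\cZ(e_0)\}$. The rotations $(y,z,w)\mapsto(y,e^{i\vartheta}z,e^{2i\vartheta}w)$ preserve $C$ and $e_0$, and hence $Y$. They act on the $y$-axis, the $z$-plane, and the $w$-plane by inequivalent irreducible representations. Therefore $Y$ is the sum of some of these three subspaces.

For $e=(0,0,w)$ the matrix $R[e]$ maps the $z$-plane into itself and acts there as a fixed nonzero real multiple of $\zeta\mapsto w\bar\zeta$. These mappings do not commute for $w=1$ and $w=i$. So $Y$ does not contain the $w$-plane. If $Y$ contained $e=(0,1,0)$, it would also contain
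$$
R[e]^2e_0=R[e]e=2Q[e_0]^{-1}DC(e).
$$
The $w$-component of this vector is not zero, which we have just excluded. Thus $Y=\bR e_0$ and $\cZ(e_0)=\bR I$.

The linear system defining $\cZ(x)$ depends analytically on $x$. Hence $\cZ(x)=\bR I$ on a dense open set, and we may work in a ball contained in this set. By Lemma \ref{lem emb} we have $D_{ij}\Phi=\xi^lD_{ijl}U$ with a smooth vector field $\xi$. Differentiating, we find that $D_k\xi^l\,D_{ijl}U$ is symmetric in $i,j,k$. This means that $D\xi(x)\in\cZ(x)$, that is, $D_k\xi^l=\lambda(x)\delta_{kl}$. Equality of mixed derivatives shows that $\lambda$ is constant. So $\xi=\lambda x+e$, and \eqref{rigid} holds with $c=\lambda(\mu-2)$. \qed

\section{Choice of the operator $F_0$}\label{sec op}

We extend functions on $S$ to $\bR^5\setminus\{0\}$ as homogeneous functions of degree zero. For $g\in C^2(S)$ and $\nu\in\bR$ let $\cD_\nu g$ be the restriction of $D^2(|x|^\nu g)$ to $S$. It is linear in $g$ and polynomial in $\nu$. Set
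$$
g_0=P|_S,\qquad\dot\cD=\frac{\partial}{\partial\nu}\cD_\nu g_0\Big|_{\nu=\mu}=D^2(U\ln|x|)\big|_S .
$$

Call a smooth function $a:S\to\bS$ \emph{admissible} if, for every $\theta\in S$, the matrix $a(\theta)$ is positive definite and orthogonal to $T_\theta$. Admissible functions exist. Indeed, $T_\theta$ contains no nonzero semidefinite matrix, so by separation $T_\theta^\perp$ contains a positive definite one. Its projections on $T_{\theta'}^\perp$ are positive definite for $\theta'$ near $\theta$, and it remains to use a partition of unity.

For admissible $a$ set
$$
L\phi=\langle a,\cD_\mu\phi\rangle,\qquad\ell=\langle a,\dot\cD\rangle .
$$
Then $L$ is a second-order elliptic operator on $S$ with smooth coefficients, and $Lg_0=0$ since $D^2U(\theta)\in T_\theta$.

The function $a$ is going to be the gradient of $F_0$ on $\Sigma$. For a rotation invariant operator, the infinitesimal rotations of $U$ solve the linearized equation. We now use the freedom in the choice of $a$ to remove all such solutions. Arguments of this type go back to Uhlenbeck \cite{Uh}.

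\begin{lemma}\label{lem nondeg}
There is an admissible $a$ for which the system
\begin{equation}\label{system}
L\phi+\tau\ell=0,\qquad\int_S\phi g_0=0
\end{equation}
has no solution $(\phi,\tau)\in C^2(S)\times\bR$ other than $(0,0)$.
\end{lemma}

Proof. Solutions of \eqref{system} are smooth. They form the kernel of the operator
$$
E_a(\phi,\tau)=\Big(L\phi+\tau\ell,\int_S\phi g_0\Big),\qquad
E_a:C^{5/2}(S)\times\bR\to C^{1/2}(S)\times\bR,
$$
which is Fredholm of index zero. Choose an admissible $a$ for which the dimension of the kernel is minimal. Suppose that the kernel contains some $\xi=(\phi,\tau)\neq0$.

Then there is a nonzero functional vanishing on the range of $E_a$. Since $Lg_0=0$, the range contains $(0,1)$. Hence this functional has the form $(f,c)\mapsto\int_S\psi f$, where $\psi\not\equiv0$ solves $L^*\psi=0$ and so is smooth. We denote the functional by $\psi$ as well.

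Put $W=\cD_\mu\phi+\tau\dot\cD$. Let $W^\perp(\theta)$ be the orthogonal projection of $W(\theta)$ on $T_\theta^\perp$, and let $b=\psi W^\perp$. For small $\kappa>0$ the function $a+\kappa b$ is admissible. Also $E_{a+\kappa b}=E_a+\kappa E'$, where $E'$ is bounded and
$$
\psi(E'\xi)=\int_S\psi^2|W^\perp|^2 .
$$

Let $Y$ be a closed complement of $\ker E_a$. For small $\kappa$ the operators $E_a+\kappa E'$ are uniformly bounded from below on $Y$. So the projection along $Y$ maps $\ker(E_a+\kappa E')$ injectively into $\ker E_a$. By minimality this mapping is onto. Hence there are $\xi_\kappa\in Y$ with $(E_a+\kappa E')(\xi+\xi_\kappa)=0$, and $\|\xi_\kappa\|=O(\kappa)$. We apply $\psi$, divide by $\kappa$, and let $\kappa\downarrow0$. This gives $\psi(E'\xi)=0$. Thus $W(\theta)\in T_\theta$ on the nonempty open set where $\psi\neq0$.

Now consider $\Phi=|x|^\mu(\phi+\tau g_0\ln|x|)$. We have
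$$
D^2\Phi(r\theta)=r^{\mu-2}\big(W(\theta)+\tau\ln r\,D^2U(\theta)\big),
$$
which is in $T_\theta$ if $\psi(\theta)\neq0$. By Lemma \ref{lem rigid}, for $r\theta$ in some ball,
$$
W(\theta)+\tau\ln r\,D^2U(\theta)=cD^2U(\theta)+r^{-1}D^2D_eU(\theta).
$$
The functions $1$, $\ln r$, $r^{-1}$ are linearly independent on any interval. Hence $\tau=0$, and $\cD_\mu(\phi-cg_0)=0$ on an open subset of $S$. Since $(\cD_\mu g)\theta\cdot\theta=\mu(\mu-1)g$ for any $g$, we get $\phi=cg_0$ on that subset.

The function $\phi-cg_0$ solves $L(\phi-cg_0)=0$ on $S$. By Aronszajn's unique continuation theorem \cite{Ar}, it vanishes identically. The second equation in \eqref{system} now gives $c=0$. So $\xi=0$, which is a contradiction. \qed

From now on $a$ is the function from Lemma \ref{lem nondeg}.

\begin{lemma}\label{lem F0}
There exist $\delta_0\in(0,1)$, $F_0\in\cF_{\delta_0}$, and a constant $N$ such that $a$ is $\bS_{\delta_0}$-valued and
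\begin{equation}\label{taylor}
\big|F_0(D^2U(\theta)+M)-\langle a(\theta),M\rangle\big|\leq N|M|^2,\qquad\theta\in S,\ M\in\bS .
\end{equation}
\end{lemma}

Proof. By Lemma \ref{lem emb} we may regard $a$ as a smooth function on $\Sigma$, homogeneous of degree zero. Let
$$
\cN_\kappa=\{M:\dist(M,\Sigma)<\kappa|M|\}.
$$
For small $\kappa$ the nearest point projection $\pi:\cN_\kappa\to\Sigma$ is smooth and homogeneous of degree one. Define
$$
f(M)=\langle a(\pi M),M-\pi M\rangle .
$$
On $\Sigma$ we have $f=0$ and, because $a$ is orthogonal to the tangent spaces, $Df=a$. Fix $\kappa_1\in(0,1)$ and $\delta_0<\delta_*$ such that $f$ is defined and $Df\in\bS_{\delta_0}$ in $\cN_{2\kappa_1}$.

We claim that, if $\kappa\leq\kappa_1/2$ is small enough, then
\begin{equation}\label{ell}
f(M)-f(Q)\geq\cM^-_{\delta_0}(M-Q),\qquad M,Q\in\cN_\kappa .
\end{equation}
We may assume that $\max(|M|,|Q|)=1$. If $|M-Q|\leq\kappa_1/2$, the segment joining $M$ and $Q$ lies in $\cN_{2\kappa_1}$, and \eqref{ell} follows by integration. Let $|M-Q|>\kappa_1/2$. Observe that $\cM^-_{\delta_0}\leq\cM^-_{\delta_*}-(\delta_*-\delta_0)|\cdot|$. By applying \eqref{hyp} to $\pi M-\pi Q$ we obtain
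$$
\cM^-_{\delta_0}(M-Q)\leq-(\delta_*-\delta_0)(\kappa_1/2-2\kappa)+N\kappa,
$$
with $N$ independent of $\kappa$. Since also $|f(M)|+|f(Q)|\leq N\kappa$, the claim follows.

Fix such a $\kappa$ and set
$$
F_0(M)=\sup_{Q\in\cN_\kappa}\big[f(Q)+\cM^-_{\delta_0}(M-Q)\big].
$$
By \eqref{ell} we have $F_0=f$ in $\cN_\kappa$. Each function of $M$ in the brackets satisfies the inequalities in the definition of $\cF_{\delta_0}$. Hence $F_0$ is finite and satisfies them too. It is homogeneous because $\cN_\kappa$ is a cone. Finally, \eqref{taylor} is Taylor's formula for small $|M|$, and for other $M$ it follows from the Lipschitz continuity of $F_0$. \qed

\section{Proof of Theorem \ref{thm stable}}\label{sec proof}

The operator $F$ need not be differentiable, and we have no bounds on the second derivatives of solutions. For this reason we do not apply the implicit function theorem. We compare viscosity solutions with smooth approximate ones and use Schauder's fixed point theorem. Fixed point arguments were used to construct \emph{positive} homogeneous solutions in \cite{ASS}. Our solutions change sign, and Lemma \ref{lem nondeg} takes the place of positivity.

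Fix $\delta\in(0,\delta_0]$ and $F\in\cF_\delta$, and set $K=1+10/\delta$. Then
\begin{equation}\label{K}
\cM^+_\delta(D^2|x|^\nu)\leq(K-1)|x|^{\nu-2},\qquad\nu\in(1,2).
\end{equation}
For $h\in C(S)$ and $\nu\in(1,2)$ consider the equation
\begin{equation}\label{aux}
F(D^2u)=K|x|^{-2}(u-|x|^\nu h)\qquad\text{in }\bR^5\setminus\{0\}.
\end{equation}

\begin{lemma}\label{lem aux}
{\rm(i)} There is a unique $g=\cG(h,\nu)\in C(S)$ such that $|x|^\nu g$ is a viscosity solution of \eqref{aux}.

{\rm(ii)} There are $\sigma\in(0,1/2)$ and $N$, depending only on $\delta$, such that for any $\tilde g\in C^2(S)$
$$
\|g-\tilde g\|_{C^{2\sigma}(S)}\leq N\sup_S\big|F(\cD_\nu\tilde g)-K(\tilde g-h)\big| .
$$

{\rm(iii)} The mapping $\cG:C(S)\times(1,2)\to C^\sigma(S)$ is continuous and takes bounded sets into precompact ones.
\end{lemma}

Proof. (i) Let $u$ and $v$ be a subsolution and a supersolution of \eqref{aux}, both homogeneous of degree $\nu$. By the Crandall--Ishii lemma \cite{CIL}, the function $u-v$ satisfies
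$$
\cM^+_\delta(D^2(u-v))\geq K|x|^{-2}(u-v)
$$
in the viscosity sense. Suppose that $c:=\max_S(u-v)>0$. Then $c|x|^\nu$ touches $u-v$ from above at a point of $S$, and \eqref{K} gives $(K-1)c\geq Kc$. This is impossible, so $u\leq v$. Uniqueness follows.

By \eqref{K} the functions $\pm K\sup|h|\,|x|^\nu$ are a supersolution and a subsolution. Let $u$ be the supremum of all subsolutions lying between them. This family is invariant under $u\mapsto r^{-\nu}u(r\,\cdot)$, so $u$ is homogeneous of degree $\nu$. By Perron's method \cite{CIL} its upper semicontinuous envelope is a subsolution and its lower one is a supersolution. By the above they coincide.

(ii) Denote the supremum by $\gamma$ and put $v=|x|^\nu(g-\tilde g)$. In the viscosity sense
$$
\cM^+_\delta(D^2v)\geq K|x|^{-2}v-\gamma|x|^{\nu-2},\qquad
\cM^-_\delta(D^2v)\leq K|x|^{-2}v+\gamma|x|^{\nu-2}.
$$
By touching $v$ with multiples of $|x|^\nu$ as in (i), we get $|g-\tilde g|\leq\gamma$. So in the annulus $1/2<|x|<2$ the right-hand sides are bounded by $N\gamma$. It remains to use the Krylov--Safonov estimate (Proposition 4.10 of \cite{CC95}).

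(iii) Compactness follows from (ii) with $\tilde g=0$. Continuity follows from compactness, the stability of viscosity solutions under uniform convergence, and uniqueness. \qed

{\bf Proof of Theorem \ref{thm stable}}. Let $F$ satisfy \eqref{close}. By $N$ we denote constants that may depend on $\mu$, $a$, $F_0$, and $\delta$, but not on $F$, $\eta$, or the number $\rho$ introduced below. Let $X=C^\sigma(S)\times\bR$.

By \eqref{K} we have $L1-K\leq-1$. By the maximum principle and Schauder's estimates, for any $(k,\tau)\in X$ there is a unique $\phi=\Lambda(k,\tau)\in C^{2+\sigma}(S)$ such that
\begin{equation}\label{Lambda}
L\phi+\tau\ell=K(\phi-k),
\end{equation}
and $\|\phi\|_{C^{2+\sigma}(S)}\leq N\|(k,\tau)\|_X$. Define $J:X\to X$ by
$$
J(k,\tau)=\Big(k-\Lambda(k,\tau),\int_Skg_0\Big).
$$
This operator differs from the identity by a compact one. If $J(k,\tau)=0$, then $(k,\tau)$ solves \eqref{system}, and hence is zero. Therefore $J$ is invertible.

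Take $\rho>0$ smaller than $\varepsilon$, $\mu-1$, and $2-\mu$, so that $\rho<1/2$. Let $\|(k,\tau)\|_X\leq\rho$, and put
$$
\nu=\mu+\tau,\qquad h=g_0+k,\qquad\phi=\Lambda(k,\tau),\qquad\tilde g=g_0+\phi .
$$
On $S$ we have
$$
|\cD_\nu\tilde g-D^2U-W|\leq N\rho^2,\qquad\text{where}\quad
W=\cD_\mu\phi+\tau\dot\cD,\quad|W|\leq N\rho .
$$
By \eqref{Lambda}, $\langle a,W\rangle=K(\tilde g-h)$. Together with \eqref{taylor} and \eqref{close} this yields
$$
|F(\cD_\nu\tilde g)-K(\tilde g-h)|\leq N(\rho^2+\eta).
$$
Hence, by Lemma \ref{lem aux} (ii), the function
$$
R(k,\tau):=\cG(g_0+k,\mu+\tau)-g_0-\Lambda(k,\tau)
$$
satisfies $\|R(k,\tau)\|_{C^\sigma(S)}\leq N(\rho^2+\eta)$.

It follows that $(k,\tau)\mapsto J^{-1}(R(k,\tau),0)$ is a continuous compact mapping of the closed ball of radius $\rho$ in $X$ into the ball of radius $N_1(\rho^2+\eta)$. Here $N_1$ is independent of $F$, $\rho$, and $\eta$. Fix $\rho$ so small that $2N_1\rho\leq1$, and set $\eta=\rho^2$. By Schauder's theorem our mapping has a fixed point $(k,\tau)$. For this point $k-\Lambda(k,\tau)=R(k,\tau)$, which means that $\cG(h,\nu)=h$. By \eqref{aux}, the function $u=|x|^\nu h$ satisfies $F(D^2u)=0$ in $\bR^5\setminus\{0\}$.

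Set $u(0)=0$. Since $g_0$ takes the values $\pm1$ and $|k|<1/2$, the function $h$ changes sign. Suppose that a $C^2$ function touches $u$ from above at the origin. Then for some $q\in\bR^5$ and $c\in\bR$ we have $r^\nu h(\theta)\leq r\,q\cdot\theta+cr^2$ for all $\theta\in S$ and small $r$. Since $\nu>1$, we get $q=0$. Since $\nu<2$, we then get $h\leq0$, which is false. In the same way no $C^2$ function touches $u$ from below at the origin. Thus $u$ is a viscosity solution in $\bR^5$, and the theorem is proved for $d=5$.

For $d>5$ let $M'$ be the upper left $5\times5$ block of $M$, and use the operator $F_0(M')+\sum_{i>5}M_{ii}$. If $F\in\cF_\delta$ is close to it in the sense of \eqref{close}, then the restriction of $F$ to the matrices vanishing outside this block satisfies the assumptions for $d=5$. The resulting solution, viewed as a function on $\bR^d$, is a viscosity solution of $F(D^2u)=0$. The theorem is proved. \qed

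\section{Uniqueness for parabolic Isaacs equations with continuous leading coefficients}\label{sec uniq}

In this section $d\geq1$ is arbitrary. Fix $\delta\in(0,1]$, $K_0,T\in(0,\infty)$, $p>d+2$, and a bounded domain $\Omega\subset\bR^d$ of class $C^{1,1}$. Set $\Pi=[0,T)\times\Omega$, and let $\partial'\Pi=(\{T\}\times\bar\Omega)\cup([0,T]\times\partial\Omega)$. Solutions are understood as $L_{d+1}$-viscosity solutions of class $C(\bar\Pi)$, in the sense of \cite{CKS} and Definition 1.1 of \cite{Kr17}.

\begin{assumption}\label{ass}
(i) The sets $A$ and $B$ are at most countable. The functions $a^{\alpha\beta}:\bR^{d+1}\to\bS_\delta$ are uniformly continuous, uniformly in $\alpha,\beta$.

(ii) The functions $b^{\alpha\beta}(\sfu',t,x)$, where $\sfu'=(\sfu'_0,\dots,\sfu'_d)$, are measurable, nonincreasing in $\sfu'_0$, and Lipschitz continuous in $\sfu'$ with constant $K_0$. Also $|b^{\alpha\beta}(0,t,x)|\leq\bar H(t,x)$ for some $\bar H\in L_p(\bR^{d+1})$.
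\end{assumption}

Take a finite set $E=-E$ in the unit ball of $\bS$ which spans $\bS$, and put $\|M\|=\max_{e\in E}\langle e,M\rangle$. Then $\|M\|\geq c_0|M|$ for some $c_0>0$. For $\lambda\in[0,\delta/2]$ consider the problem
\begin{equation}\label{lam}
\partial_tu+H[u]+\lambda\|D^2u\|=0\quad\text{in }\Pi,\qquad u=g\quad\text{on }\partial'\Pi,
\end{equation}
where $H[u]$ is the sup-inf expression in \eqref{par}. This is again an equation of the form \eqref{par}, with $A\times E$ in place of $A$ and with $\bS_{\delta/2}$-valued coefficients. If the original game is finite, so is the new one.

\begin{theorem}\label{thm generic}
Under Assumption \ref{ass}, for all $\lambda\in[0,\delta/2]$ outside an at most countable set, problem \eqref{lam} has a unique solution for every $g\in C(\partial'\Pi)$.
\end{theorem}

\begin{remark}
The theorem is a short consequence of the results of \cite{Kr17}. The idea is the one by which only countably many level sets can fatten in the level set approach to mean curvature flow \cite{ES}. We do not claim that the exceptional set is empty or that it misses $\lambda=0$.
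\end{remark}

We use two results of \cite{Kr17}.

(a) (Theorems 4.2 and 4.3.) Problem \eqref{lam} has solutions $\underline v_\lambda\leq\bar v_\lambda$ such that every subsolution equal to $g$ on $\partial'\Pi$ is at most $\bar v_\lambda$, and every supersolution equal to $g$ on $\partial'\Pi$ is at least $\underline v_\lambda$. They are uniform limits of strong solutions of cut-off equations. By the maximum principle for those equations, $\underline v_\lambda$ and $\bar v_\lambda$ depend continuously on $g$ in the uniform norm.

(b) (Theorem 5.1.) If, in addition, the $a^{\alpha\beta}$ are Lipschitz continuous in $x$, uniformly in $t,\alpha,\beta$, then $\underline v_\lambda=\bar v_\lambda$.

{\bf Proof of Theorem \ref{thm generic}}. Fix $g$, let $\lambda<\lambda'$, and put $\tilde\lambda=(\lambda+\lambda')/2$. By mollifying we find $\bS_\delta$-valued functions $\tilde a^{\alpha\beta}$, Lipschitz continuous uniformly in $\alpha,\beta$, such that $|\tilde a^{\alpha\beta}-a^{\alpha\beta}|\leq c_0(\lambda'-\lambda)/2$. Let $\tilde H$ be constructed from $\tilde a^{\alpha\beta}$ and $b^{\alpha\beta}$. For all values of the arguments
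$$
H+\lambda\|M\|\leq\tilde H+\tilde\lambda\|M\|\leq H+\lambda'\|M\|,
$$
where $M$ stands for the Hessian. Hence $\bar v_\lambda$ is a subsolution, and $\underline v_{\lambda'}$ is a supersolution, of the problem corresponding to $\tilde H$ and $\tilde\lambda$. By (a) and (b), applied to that problem,
$$
\bar v_\lambda\leq\underline v_{\lambda'}\qquad\text{in }\Pi .
$$

It follows that, for fixed $g$ and $(t,x)\in\Pi$, the open intervals $(\underline v_\lambda(t,x),\bar v_\lambda(t,x))$ corresponding to different $\lambda$ are disjoint. So at most countably many of them are nonempty. Let $g$ and $(t,x)$ run through countable dense subsets of $C(\partial'\Pi)$ and $\Pi$, and discard all $\lambda$ for which one of these intervals is nonempty. For each remaining $\lambda$ we have, by continuity, $\underline v_\lambda=\bar v_\lambda$ in $\Pi$ for all $g$. The theorem is proved. \qed

\end{document}
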